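\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Ha}{\mathbb H}
\newcommand{\Pa}{\mathcal P}
\newcommand{\K}{\mathcal K}
\newcommand{\Cu}{\mathcal C}
\newcommand{\La}{\mathcal L}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\dis}{\operatorname{d}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Embedded minimal surfaces]{Embedded minimal surfaces in closed hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every closed hyperbolic manifold of dimension $n\ge5$ contains infinitely many closed embedded minimal surfaces. They can be chosen stable, $\pi_1$-injective, and with arbitrarily small second fundamental form. For these manifolds this settles the embedded form of Yau's problem on minimal surfaces in higher codimension. The surfaces are glued at random from good pants, and a first moment estimate shows that most of them have a collar whose width is a fixed negative power of the area.
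\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed hyperbolic manifold of dimension $n\ge5$. A surface in $M$ is an immersion of a closed orientable two-dimensional manifold, which may be disconnected.

\begin{definition}
A surface $F:S\to M$ is $\delta$-collared if its normal exponential map is injective on the normal vectors of length less than $\delta/2$.
\end{definition}

A collared surface is embedded. Our main result produces collared minimal surfaces which are nearly totally geodesic and nearly fill $M$.

\begin{theorem}\label{thm-main}
There is a constant $\kappa=\kappa(M)>0$ such that for every $r>0$ there exists a minimal surface $F:S\to M$ with the following properties.
\begin{enumerate}
\item It is $\operatorname{Area}(S)^{-\kappa}$-collared.
\item Its second fundamental form has norm less than $r$ everywhere.
\item Its tangent planes are $r$-dense in the bundle of $2$-planes over $M$.
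\end{enumerate}
\end{theorem}

Suppose $r\le 1/2$. Then geodesics of $S$ lift to quasigeodesics of $\Ha^n$, so each component of $S$ is $\pi_1$-injective. The second variation of area along a normal field $V$ is at least $(2-r^2)\int|V|^2$, so each component is stable. Since finitely many surfaces are never dense in $M$, letting $r\to0$ gives the next theorem.

\begin{theorem}\label{thm-main-1}
Every closed hyperbolic manifold of dimension at least five contains infinitely many closed, connected, embedded minimal surfaces which are stable and $\pi_1$-injective.
\end{theorem}

\begin{remark}
The bound $n\ge5$ in Theorem \ref{thm-main} is optimal. If $n=3$ or $4$ and $r$ is small, then (2) and (3) force two sheets to cross transversally. We do not know whether every closed hyperbolic $4$-manifold contains an embedded minimal surface.
\end{remark}

Yau asked whether every closed Riemannian $3$-manifold contains infinitely many closed minimal surfaces \cite[Problem 88]{yau}. Song \cite{song}, building on work of Marques and Neves \cite{m-n}, proved that it does, and his surfaces are embedded. In higher codimension the existence theory gives branched immersions \cite{s-u,s-y,c-z}, and self-intersections are removed by perturbing the metric \cite{jdmoore,white}. In a hyperbolic manifold, immersed minimal surfaces come from the surface subgroups of Kahn and Markovi\'c \cite{k-m} for $n=3$, of Hamenst\"adt \cite{ham} for odd $n$ (see also \cite{k-l-m}), and of Kahn and Rao \cite{k-r} for even $n$. Subgroup separability, where available, embeds such a surface in a finite cover only. To our knowledge it was not known that a general $M$ contains even one closed embedded minimal surface.

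Theorem \ref{thm-main-1} is also the two-dimensional counterpart of Problem 3.16 in \cite{b-k-r} on simple closed geodesics, which Luo and Markovi\'c \cite{l-m} have recently solved (see also \cite{h-y}). Our strategy is theirs. They bound the measure of the geodesic segments that nearly meet themselves by a first moment computation. The bound passes to closed geodesics because a distant change moves a geodesic by an exponentially small amount. For surfaces there is no smooth family that could play the role of the Liouville measure, and most of our work goes into building a substitute.

\subsection{Notation and conventions}
We put $m=n-2$ and $\iota=\frac14\min\{1,\operatorname{inj}(M)\}$. The parameter $R$ is always sufficiently large. The constants $c,C>0$, and those implicit in $O(\cdot)$ and $\asymp$, depend only on $M$.

We regard $\Ha^n$ as a hyperboloid in $\R^{2,1}\oplus\R^m$, with $\Ha^2=\Ha^n\cap\R^{2,1}$. The groups $\operatorname{Isom}(\Ha^2)$ and $\mathrm O(m)$ are commuting subgroups of $G=\operatorname{Isom}(\Ha^n)$. Let $G^\circ$ be the identity component, and $\Gamma=\pi_1(M)\cap G^\circ$. For $x\in\Ha^n$, let $\|\cdot\|_x$ be the operator norm associated with the positive form $\langle v,v\rangle+2\langle v,x\rangle^2$. We say that $g,g'\in G$ are \emph{$r$-close at $x$} if $\|g^{-1}g'-1\|_x=O(r)$.

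\subsection{Random minimal surfaces}
Let $P$ be the hyperbolic pair of pants whose three cuffs have length $R$. Glue $P$ to its mirror image with left twists of lengths $\tau,\tau,1$ along the first, second and third cuff, and call the result $\Sigma_0$. Here $\tau\in(0,1)$ is an absolute constant, fixed in Lemma \ref{lem-height}.

Let $\Sigma$ be a finite cover of $\Sigma_0$. The closed geodesics lying over cuffs are again called cuffs, and they cut $\Sigma$ into \emph{pieces}. Let $\Pa$ be a finite set, whose elements we call \emph{states}. Suppose that each cuff $\gamma$ of $\Sigma$ carries a permutation $\sigma_\gamma$ of $\Pa$. Take one copy of each piece for each state. Along $\gamma$, glue the copy $s$ on the side of $P$ to the copy $\sigma_\gamma(s)$ on the other side. This gives a cover $S_\sigma\to\Sigma$ of degree $|\Pa|$.

\begin{lemma}\label{lem-random}
There are an integer $C_0\ge1$ and, for each $R$, a set $\Pa$ with $e^R\le|\Pa|\le e^{C_0R}$, such that the following holds. Let $\Sigma$ be a finite cover of $\Sigma_0$ in which some of the cuffs over the third cuff are declared active. Let $\sigma_\gamma$ be the independent random permutations defined in Subsection \ref{sec-assembly}. Then for every outcome $\sigma$ there is a minimal immersion $F_\sigma:S_\sigma\to M$ which distorts the metric by a factor $1+O(R^{-19})$ and has second fundamental form $O(R^{-19})$. Its tangent planes are $o(1)$-dense as $R\to\infty$.
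\end{lemma}

\subsection{Near collisions}
We fix the scales
$$
H=6C_0R,\qquad K=\Big\lceil\frac{C_0R}{\log R}\Big\rceil,\qquad d_k=(1000+5k)\log R,\qquad \delta=R^{-29}e^{-2d_K}.
$$
Thus $d_K\le H$ and $\delta=R^{-10K+O(1)}$. A \emph{marked point} is a pair $\bx=(x,s)$, where $x\in\Sigma$ lies on no cuff and $s\in\Pa$. It defines a point of $S_\sigma$ for every $\sigma$.

\begin{definition}
Given marked points $\bx,\by$, let $\K(\bx,\by)$ be the event that $\dis_{S_\sigma}(\bx,\by)\ge\iota$, and that
$$
\dis_M(F_\sigma(w),F_\sigma(\by))\le3\delta
$$
for some $w\in S_\sigma$ within distance $1/R$ of $\bx$.
\end{definition}

A point of $M$ chosen uniformly lies within $\delta$ of a given disc with probability $O(\delta^{n-2})$. The next theorem bounds the probability of $\K(\bx,\by)$ by roughly $\delta^{2.6}$, which is enough for us.

\begin{theorem}\label{thm-measure}
There exist a cover $\Sigma\to\Sigma_0$ of degree at most $e^{C_0R}$, and a choice of active cuffs, such that
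$$
\mathbb P\big(\K(\bx,\by)\big)\le R^{-26K}
$$
for all marked points $\bx,\by$.
\end{theorem}

\subsection{Proof of Theorem \ref{thm-main}}
Take $\Sigma$ from Theorem \ref{thm-measure}. In the interiors of the two pants of $\Sigma_0$ choose $1/R$-dense sets with $R^{O(1)}$ points, and $\delta$-dense sets with $R^{O(1)}\delta^{-2}$ points. Let $\bx$ run through the marked points over the former, and $\by$ through those over the latter. The probability that some $\K(\bx,\by)$ occurs is at most
$$
R^{O(1)}e^{4C_0R}\delta^{-2}R^{-26K}\le R^{4K+20K-26K+O(1)},
$$
which tends to zero. Choose $\sigma$ for which none occurs. Then, for $a,b\in S_\sigma$,
\begin{equation}\label{eq-sep}
\dis_M(F_\sigma(a),F_\sigma(b))<\delta\quad\Longrightarrow\quad\dis_{S_\sigma}(a,b)<2\iota.
\end{equation}

Suppose two normal segments of length less than $\delta/2$, issuing from $a$ and $b$, have the same endpoint. By (\ref{eq-sep}) they lift to normal segments of one lift of the surface, with a common endpoint $o\in\Ha^n$. The second fundamental form is less than one, so $\cosh\dis(o,\cdot)$ is strictly convex on this lift and has at most one critical point. Hence the segments coincide, and $F_\sigma$ is $\delta$-collared.

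The area is at least $|\Pa|\ge e^R$, and $\delta\ge e^{-12C_0R}$. This proves (1) with $\kappa=12C_0$. Properties (2) and (3) follow from Lemma \ref{lem-random} when $R$ is large. \qed

\subsection{Outline and organization}
Sections 2 and 3 prove Lemma \ref{lem-random}. The states are good pants. Section 2 is a version of the construction in \cite{k-m,ham,k-r}. The use of mixing, feet, twists and Hall's theorem is due to those authors, and we give proofs because we need polynomially small errors. In Section 3 we find the minimal surface near a glued surface (compare \cite{seppi} for $n=3$). We also show that bending along a cuff at distance $d$ moves it by a definite multiple of $e^{-2d}$ times the bending vector.

To prove Theorem \ref{thm-measure} we use active cuffs at distances $d_1,\dots,d_K$ from $\bx$ to randomize its position at $K$ successive scales. Each of these cuffs must act on $\bx$ essentially along a single path, and must act differently on $\by$. The difficulty is that $d_K$ is much larger than the logarithm of the area. Section 4 constructs a cover in which this is nevertheless possible, and Section 5 completes the proof.

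\section{Good pants and their feet}

In this section $\epsilon=R^{-40}$. We work in the upper half-space with boundary $\R^{n-1}\cup\{\infty\}$, where $\Ha^2$ lies over the line $\R e_1$.

\subsection{Good pairs}
Let $\mathfrak z$ be the Lie algebra of $Z=\R_+\times\mathrm{SO}(n-1)$, with the Hilbert--Schmidt norm. An element of $G^\circ$ is \emph{good} if it is conjugate to a linear map $e^R\exp(\epsilon a)$ with $a\in\mathfrak z$, $|a|\le1$. Equivalently, its derivative at its attracting fixed point is $e^{-R}\exp(\epsilon a')$ with $|a'|\le1$. We write $A^+$ and $A^-$ for the attracting and repelling fixed points of $A$.

Let $I(x)=x/|x|^2$. Its derivative is $I'(x)=|x|^{-2}r_x$, where $r_x$ is the reflection in $x^\perp$. Every $B\in G^\circ$ which does not fix $\infty$ can be written uniquely as
\begin{equation}\label{eq-bruhat}
B(x)=p+\mu I(x-q),
\end{equation}
where $\mu$ is an orientation reversing linear similarity. In these coordinates Haar measure is proportional to $|\mu|^{1-n}\,dp\,dq\,d\mu$, where $|\mu|$ is the ratio of $\mu$. If $B$ has translation length $R+O(1)$, the identity $|B^+-p|=|B'(B^+)|\,|B^+-q|$ gives
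\begin{equation}\label{eq-mult}
B'(B^+)=\mu I'(p-q)\big(1+O(e^{-R})\big).
\end{equation}
Conversely, if $|\mu|\asymp e^{-R}|p-q|^2$, then $B$ contracts a ball about $p$ into itself and (\ref{eq-mult}) holds.

\begin{definition}
A pair $(A,B)$ is good if $A$, $B$ and $AB$ are good and, in coordinates where $A^-=0$ and $A^+=\infty$, the map $B$ has the form (\ref{eq-bruhat}) with $p\cdot q>0$. Its foot is the point $q=B^{-1}(A^+)$. We let $\Pa$ be the set of $\Gamma$-conjugacy classes of good pairs in $\Gamma\times\Gamma$.
\end{definition}

The three \emph{cuffs} of the pair are $A$, $B$ and $(AB)^{-1}$. Permuting them cyclically defines the second and third foot.

A trace computation shows that $\pi_1(P)<\operatorname{Isom}(\Ha^2)$ is generated by the good pair $(A_0,B_0)$, where $A_0(x)=e^Rx$ and
$$
q_0=e_1,\qquad p_0=e^{-R/2}e_1,\qquad \mu_0=\Big(\frac{1-e^{-R/2}}{2\cosh(R/2)}\Big)^2r_{e_1}.
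$$
So a pair is the same as a homomorphism $\rho$ from $\pi_1(P)$.

The seams cut $P$ into two hexagons. Cut $P$ instead along the three perpendiculars from the centre of one hexagon to the cuffs. These have bounded length. We obtain a fundamental domain $D$ in the universal cover $\wt P\subset\Ha^2$, invariant under the rotation of order three which permutes the cuffs. Its side on the axis of $A_0$ runs, up to a bounded error, from $o=(0,e^{-R/2})$ to $A_0o$. The translates $D$, $A_0^{-1}D$ and $B_0D$ meet at bounded distance from $o$.

\begin{lemma}\label{lem-pants}
Cyclic permutation of the cuffs preserves good pairs. For each good pair $\rho$ there is a map $g_\rho:\wt P\to G$, constant on the translates of $D$, with the following properties.
\begin{enumerate}
\item $g_\rho(Ux)=\rho(U)g_\rho(x)U^{-1}$ for $U\in\pi_1(P)$.
\item The values on adjacent translates are $\epsilon$-close at their common points.
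\item For $i=1,2,3$, some $f_i\in G$ maps the $i$-th oriented axis and foot of $(A_0,B_0)$ to those of $\rho$, and is $\epsilon$-close to $g_\rho|_D$ at every point of $D$ on that axis.
\end{enumerate}
\end{lemma}

\begin{proof}
Conjugate so that $A=e^R\exp(\epsilon a)$ and $q=e_1$. The coordinates of $AB$ are $(Ap,q,A\mu)$. Applying (\ref{eq-mult}) to $B$ and $AB$ gives $|Ap-q|\asymp e^{R/2}|p-q|$, and hence $|p|\asymp e^{-R/2}$. Up to factors $1+O(e^{-R/2})$, the derivatives of $B$ and $AB$ at their attracting fixed points are therefore
\begin{equation}\label{eq-two}
\mu I'(q)\qquad\text{and}\qquad A\mu I'(Ap).
\end{equation}
Both are $e^{-R}(1+O(\epsilon))$. Since $p\cdot q>0$, it follows that $\mu\mu_0^{-1}=1+O(\epsilon)$ and $p=p_0+O(\epsilon|p_0|)$. As $BB_0^{-1}(x)=p+\mu\mu_0^{-1}(x-p_0)$, we find that
\begin{equation}\label{eq-standard}
A^{-1}A_0\ \text{ and }\ BB_0^{-1}\ \text{ are $\epsilon$-close to $1$ at $o$.}
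\end{equation}
Put $g_\rho=\rho(U)U^{-1}$ on $UD$. Then (1) holds, and (2) is equivalent to (\ref{eq-standard}).

Property (2) is invariant under the rotation of $D$. So it remains to deduce (3) for $i=1$, together with the condition $p\cdot q>0$, from (\ref{eq-standard}) alone. By (\ref{eq-standard}), $A^{-1}$ maps the ball $|x|\le e^{-R/2}$ into the ball $|x|\le C\epsilon e^{-R/2}$. Hence $|A^-|=O(\epsilon e^{-R/2})$, and in the same way $|I(A^+)|=O(\epsilon e^{-R/2})$. Using (\ref{eq-standard}) again,
\begin{equation}\label{eq-pq}
B^{-1}(A^+)=q_0+O(\epsilon),\qquad B(A^+)=p_0+O(\epsilon|p_0|).
\end{equation}
We can thus take for $f_1$ a product of a translation of size $O(\epsilon e^{-R/2})$, the $I$-conjugate of another such translation, and an element $1+O(\epsilon)$ of $Z$. Each factor is $\epsilon$-close to $1$ between $o$ and $A_0o$. The estimates (\ref{eq-pq}) persist after conjugation by $f_1$, which gives $p\cdot q>0$.
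\end{proof}

We fix these choices for each state $s\in\Pa$, compatibly with conjugation in $\Gamma$, and write $g_s$ for the map. The proof shows that $A$ and $B$ move a common point by $O(R)$. Hence $|\Pa|\le e^{C_0R}$ for some integer $C_0$.

\subsection{The distribution of feet}
Let $A\in\Gamma$ be good, and choose coordinates with $A=e^R\exp(\epsilon a)$. Let $N_A$ be the quotient of the cylinder $(\R^{n-1}\setminus\{0\},|dq|/|q|)$ by the centralizer of $A$ in $\Gamma$. It has bounded geometry and volume $O(R)$. Let $\Pa_A$ be the set of states whose first cuff is conjugate to $A$. Each of them has a foot $q(s)\in N_A$.

\begin{lemma}\label{lem-count}
The axes of good elements of $\Gamma$ are $o(1)$-dense in $T^1M$. For each good $A\in\Gamma$, every $\epsilon$-ball $X\subset N_A$ contains the feet of $(1+O(\epsilon))\,\mathbf m(X)$ states. Here $\mathbf m$ is a measure whose density at $q$ depends only on the line $\R q$, and is comparable to a number $\mathcal N\ge e^{3R/2}$.
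\end{lemma}

\begin{proof}
We use exponential mixing \cite{moore}: there are $c,k>0$ such that for smooth functions on $\Gamma\backslash G^\circ$, with its probability measure,
$$
\langle B\phi_1,\phi_2\rangle=\int\phi_1\int\phi_2+O\big(e^{-c\dis(x_0,Bx_0)}\|\phi_1\|_{C^k}\|\phi_2\|_{C^k}\big),
$$
where $x_0$ is a base point. Applied to bump functions of radius $\epsilon^2$, as in \cite{e-m}, it gives the following. Let $\mathcal B\subset G^\circ$ be a bounded set, and suppose $\dis(x',Bx)\ge R/3$ for two points $x,x'$ and all $B\in\mathcal B$. Let $\mathcal U$, $\mathcal U'$ be symmetric $\epsilon^2$-neighbourhoods of $1$, measured at $x$ and $x'$ respectively. Then
\begin{equation}\label{eq-count}
(1-\epsilon)\operatorname{vol}\{B:\mathcal U'B\,\mathcal U\subset\mathcal B\}\le|\Gamma\cap\mathcal B|\le(1+\epsilon)\operatorname{vol}(\mathcal U'\mathcal B\,\mathcal U).
\end{equation}

First take $x=x'=(0,1)$. Let $\mathcal B$ consist of the maps with $p$ and $q$ within $\epsilon$ of $e_1$ and $-e_1$, and with $|\log(e^R\mu I'(p-q))|\le\epsilon/2$. By (\ref{eq-mult}) and (\ref{eq-count}) it contains a good element of $\Gamma$. The coordinates are arbitrary, so the first assertion follows.

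For the second, let $\mathcal B$ be the set of $B$ such that $(A,B)$ is good with foot in a lift of $X$. Let $\mathfrak z_q$ be the orthogonal complement of the stabilizer of $q$ in $\mathfrak z$. We replace $\mu$ and $p$ by $a_1\in\mathfrak z$ and $a_2\in\mathfrak z_q$, where
$$
\mu I'(q)=e^{-R}\exp(\epsilon a_1),\qquad Ap=e^{R/2}\exp(\epsilon a_2)q.
$$
These are bounded on $\mathcal B$, and $I'(Ap)=e^{-R}I'(q)\exp(-2\epsilon a_2)$. By (\ref{eq-two}), up to errors $O(\epsilon)$ the pair is good exactly when
$$
|a_1|\le1,\qquad|a+a_1-2a_2|\le1.
$$
This bounded convex body contains the ball of radius $1/6$ about $(-a/2,0)$. Its volume $\varphi(q)\asymp1$ is a Lipschitz function of the line $\R q$. Haar measure equals
$$
(1+O(\epsilon))\,\mathcal N\,da_1\,da_2\,\frac{dq}{|q|^{n-1}},\qquad\mathcal N\asymp\epsilon^{\dim\mathfrak z+n-1}e^{(n-1)R/2}.
$$
Take $x=(0,1)$ and $x'=o$, with $|q|\asymp1$. Multiplication by $\mathcal U'$ and $\mathcal U$ changes $p,q,\mu$ by relative amounts $O(\epsilon^2)$, so it changes $a_1,a_2$ by $O(\epsilon)$. Now (\ref{eq-count}) gives the claim, with density $\mathcal N\varphi$.
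\end{proof}

In particular $|\Pa|\ge e^R$.

\begin{lemma}\label{lem-match}
For $|t|\le1$ there is a permutation $\sigma$ of $\Pa_A$ such that $q(\sigma(s))$ is within $O(R^{-39})$ of $-e^tq(s)$ for every $s$.
\end{lemma}

\begin{proof}
The map $q\mapsto-e^tq$ is an isometry of $N_A$ which preserves $\mathbf m$. Let $\nu$ count the feet, and let $\nu'$ count their images. Write $X^r$ for the open $r$-neighbourhood of a set $X$. Averaging Lemma \ref{lem-count} over balls gives
$$
\nu(X)\le(1+C\epsilon)\mathbf m(X^\epsilon),\qquad\mathbf m(X)\le(1+C\epsilon)\nu(X^\epsilon),
$$
and likewise for $\nu'$. The Cheeger constant of $N_A$ is at least $c/R$. So $\mathbf m(X^r)\ge(1+cr/R)\mathbf m(X)$ whenever $X^r$ has at most half of the mass. Let $r$ be a large constant multiple of $R\epsilon$. For such $X$ we obtain $\nu'(X)\le\nu(X^r)$ and $\nu(X)\le\nu'(X^r)$.

If $X^r$ has more than half of the mass, apply the second inequality to $Y=N_A\setminus X^{2r}$. It gives $\nu(Y)\le\nu'(N_A\setminus X)$. Thus $\nu'(X)\le\nu(X^{2r})$ in all cases, and Hall's marriage theorem applies.
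\end{proof}

By Lemma \ref{lem-pants}, both lemmas hold equally for the second and third cuffs.

\section{Minimal surfaces near bent planes}

\subsection{Existence}
A \emph{bent plane} is a measurable map $g:\Ha^2\to G$ such that $g(x)$ and $g(y)$ are $R^{-19}$-close at $x$ whenever $\dis(x,y)\le4$. Let $\bar g$ be the matrix valued convolution of $g$ with a fixed smooth radial kernel of mass one and radius one. For a small function $u:\Ha^2\to\R^m$ put
\begin{equation}\label{eq-graph}
F(x)=\big[\bar g(x)(x+u(x))\big],
\end{equation}
where the bracket denotes radial projection to the hyperboloid. Let $\La=\Delta-2$. All H\"older norms are uniform norms on unit balls.

\begin{lemma}\label{lem-exist}
In a fixed small ball of $C^{2,1/2}(\Ha^2,\R^m)$ there is a unique $u$ for which $F$ is minimal. Its norm is $O(R^{-19})$.
\end{lemma}

\begin{proof}
Near a point $x_0$ write $\bar g=g(x_0)(1+\xi)$. Then $\xi=O(R^{-19})$ in $C^3$. The map $F$ is minimal if and only if the $\R^m$-component of $\bar g^{-1}$ applied to the mean curvature vector vanishes. The Jacobi operator of $\Ha^2$ is $\La$, so this equation reads
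\begin{equation}\label{eq-minimal}
\La\big(u+(\xi x)^\perp\big)+Q(\xi,u)=0.
\end{equation}
Here $\perp$ denotes the $\R^m$-component, and $Q$ is a smooth function of the $2$-jets of $\xi$ and $u$ with no constant or linear term. By the maximum principle and Schauder estimates, $\La:C^{2,1/2}\to C^{0,1/2}$ is invertible. The contraction principle finishes the proof.
\end{proof}

Consequently $F$ is locally within $O(R^{-19})$, in $C^2$, of the isometric embedding $x\mapsto g(x_0)x$.

\subsection{The effect of a distant bend}
For a line $\ell\subset\Ha^2$ put
$$
E(w,\ell)=e^{-(2-1/R)\dis(w,\ell)}.
$$
If $\dis(w,\ell)=O(R)$, this is comparable to $e^{-2\dis(w,\ell)}$.

Fix $w\notin\ell$. Let $z$ be its projection to $\ell$, and let $t$ be the signed distance to $\ell$, negative at $w$. We say that $g$ has an \emph{isolated bend} $b\in\R^m$ along $\ell$ if the following holds. There is $\Xi$ in the Lie algebra of the stabilizer of $\ell$, of size $O(R^{-20})$, such that $(\Xi x)^\perp=b\sinh t(x)$ on $\Ha^2$, and
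$$
\big\|g(x)^{-1}g(y)-1-\big(1_{t>0}(y)-1_{t>0}(x)\big)\Xi\big\|_x=O(R^{-38})
$$
whenever $\dis(x,z)\le10\log R$ and $\dis(x,y)\le2$.

The function
$$
\psi(t)=\frac1\pi\Big(1+\sinh t\,\Big(\frac\pi2+\arctan\sinh t\Big)\Big)
$$
satisfies $\La\psi=0$. The difference $\psi(t)-\sinh t$ is bounded for $t\ge0$, and $\psi(-d)\sim\frac4{3\pi}e^{-2d}$ as $d\to\infty$.

\begin{lemma}\label{lem-effect}
Let $\mathcal F$ be a locally finite family of lines missing $w$. Suppose the bent planes $g,g'$ agree outside the half-planes cut off from $w$ by these lines. Let $u,u'$ be given by Lemma \ref{lem-exist}, and put $v=u'-u$. Then
\begin{equation}\label{eq-upper}
|v(w)|\le CR^{-19}\sum_{\ell'\in\mathcal F}E(w,\ell').
\end{equation}
Suppose also that $g,g'$ have isolated bends $b,b'$ along a line $\ell\in\mathcal F$ at distance $d$ from $w$, where $5\le d=O(R)$. Then
\begin{equation}\label{eq-effect}
\big|v(w)-\psi(-d)(b'-b)\big|\le CR^{-29}e^{-2d}+CR^{-19}\sum_{\ell'\in\mathcal F\setminus\{\ell\}}E(w,\ell').
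\end{equation}
\end{lemma}

\begin{proof}
Let $\Omega_{\ell'}$ be the $2$-neighbourhood of the half-plane cut off by $\ell'$, and let $\Omega$ be the union of these sets. Let $\mathbf n(y)$ be the $C^{2,1/2}$ norm of $v$ on the unit ball about $y$. By (\ref{eq-minimal}), the $C^{0,1/2}$ norm of $\La v$ on this ball is $O(R^{-19})$, and it is $O(R^{-19}\mathbf n(y))$ if $y\notin\Omega$.

The Green function $\mathbf G$ of $-\La$ is $O(e^{-2\dis})$ away from its logarithmic pole. Writing $k_a=e^{-a\dis}$ and using Schauder estimates, we obtain
$$
\mathbf n\le CR^{-19}\,k_2*(1_\Omega+\mathbf n).
$$
Integration in Fermi coordinates gives $k_2*k_{2-1/R}\le CR\,k_{2-1/R}$. Since $\mathbf n$ is bounded and $k_2$ is integrable, iteration yields
\begin{equation}\label{eq-n}
\mathbf n\le CR^{-19}\,k_{2-1/R}*1_\Omega.
\end{equation}
For $y\in\Omega_\ell$ we have
\begin{equation}\label{eq-through}
\dis(w,y)\ge\dis(w,\ell)+\dis(z,y)-C,
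\end{equation}
and similarly for every line of $\mathcal F$. So $(k_{2-1/R}*1_\Omega)(w)\le C\sum E(w,\ell')$, which proves (\ref{eq-upper}).

To prove (\ref{eq-effect}), split the integral $v(w)=-\int\mathbf G(w,y)\La v(y)\,dy$ into four parts.
\begin{itemize}
\item By (\ref{eq-n}), the complement of $\Omega$ contributes $O(R^{-37}\sum_{\mathcal F}E(w,\ell'))$.
\item Each $\Omega_{\ell'}$ with $\ell'\ne\ell$ contributes $O(R^{-19}E(w,\ell'))$.
\item By (\ref{eq-through}), the part of $\Omega_\ell$ farther than $10\log R$ from $z$ contributes $O(R^{-29}e^{-2d})$.
\item On the rest of $\Omega_\ell$, equation (\ref{eq-minimal}) and the identity $\La\sinh t=0$ give
$$
\La v=-\La(\theta\sinh t)\,(b'-b)+O(R^{-38}),
$$
where $\theta$ is the convolution of $1_{t>0}$ with our kernel.
\end{itemize}
The function $\La(\theta\sinh t)$ is bounded and supported in $\{|t|\le1\}$. So we may extend the last integral to all of $\Ha^2$, at a cost of $O(R^{-30}e^{-2d})$. Finally,
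$$
\mathbf G*\La(\theta\sinh t)=\psi-\theta\sinh t,
$$
because both sides are bounded and have the same image under $\La$. The right side equals $\psi(-d)$ at $w$.
\end{proof}

\subsection{The surface $\Sigma_0$}\label{sec-model}
The doubles of the three seams, extended along the twists, are homotopic to three disjoint nonseparating geodesics. They form a second pants decomposition of $\Sigma_0$. The seams have length $O(e^{-R/4})$, so the lengths of these geodesics tend to $2\tau$, $1+\tau$ and $1+\tau$. We call the first one $\alpha$. It is disjoint from the third cuff.

Thus $\Sigma_0$ stays in a compact part of moduli space. Its cuffs have total length $3R$, so a unit ball in $\Ha^2$ meets $O(R)$ of their lifts. We call these lifts \emph{cuff lines}, and their complementary regions \emph{tiles}.

\subsection{Proof of Lemma \ref{lem-random}}\label{sec-assembly}
The tile adjacent to $\wt P$ along its $i$-th axis is $T_i\wt P$, where $T_i$ is a glide reflection along that axis. In coordinates adapted to the axis, $T_i(x)=e^{t_i}r_{e_1}x$ with $|t_i|\le1$. Apply Lemma \ref{lem-match} with $t=t_i$ to each conjugacy class of $i$-th cuffs. This gives a permutation $\sigma_i$ of $\Pa$.

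For third cuffs, divide each $N_A$ into the Voronoi cells of a maximal $R^{-20}$-separated set. The third feet then divide $\Pa$ into classes. Let $\gamma$ be a cuff of $\Sigma$ over the $i$-th cuff. We put
$$
\sigma_\gamma=\sigma_i\ \text{ if $\gamma$ is inactive},\qquad\sigma_\gamma=\pi_\gamma\circ\sigma_3\ \text{ if $\gamma$ is active}.
$$
Here the $\pi_\gamma$ are independent, and uniformly distributed among the permutations which preserve every class.

Suppose $s'=\sigma_\gamma(s)$. Choose representatives with the same $i$-th cuff, so that the foot of $s'$ is near $-e^{t_i}$ times the foot of $s$. Let $f_i,f_i'$ be their frames from Lemma \ref{lem-pants}. The element $f_i^{-1}f_i'T_i^{-1}$ fixes both ends of the axis and nearly fixes $T_i(e_1)$. Hence there is $\omega\in\mathrm O(m)$, which we fix for each triple $(i,s,s')$, such that
\begin{equation}\label{eq-jump}
f_i^{-1}f_i'T_i^{-1}\omega=\exp\Xi,\qquad\Xi\in\mathfrak z.
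\end{equation}
We have $|\Xi|=O(R^{-39})$ at inactive cuffs, and $|\Xi|=O(R^{-20})$ at active ones. Extend $g_s$ to $T_i\wt P$ by $x\mapsto g_{s'}(T_i^{-1}x)T_i^{-1}\omega$. The extension is equivariant under the stabilizer of the axis. By Lemma \ref{lem-pants}, its jump is $\epsilon$-close to $\exp\Xi$ at every point of the axis.

A universal covering $\Ha^2\to S_\sigma$ of a component assigns a state to each tile. The tiles form a tree, so repeating the extension defines $g:\Ha^2\to G$. This map is unique up to multiplication by $\Gamma$ on the left and by $\mathrm O(m)$ on the right. A ball of radius four meets $O(R)$ cuff lines, so $g$ is a bent plane.

For a deck transformation $U$ we have $g(Ux)U=Vg(x)\omega$, with constant $V\in\Gamma$ and $\omega\in\mathrm O(m)$. By the uniqueness in Lemma \ref{lem-exist}, $F(Ux)=VF(x)$. So $F$ descends to a minimal immersion $F_\sigma$, with the stated bounds. Every state occurs in $S_\sigma$. At the foot of its first cuff, the surface is nearly tangent to the plane spanned by the axis and the foot. These planes are $o(1)$-dense by Lemma \ref{lem-count}. \qed

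\medskip
Suppose that a line $\ell$ over an active cuff is the only such line within $10\log R+3$ of a point $z\in\ell$. Then $g$ has an isolated bend $b$ along $\ell$, as seen from any $w$ which projects to $z$.

\begin{lemma}\label{lem-spread}
In this situation, fix the state $s$ and the map $g$ on the tile adjacent to $\ell$ on the side of $w$. The probability that $b$ lies in a given set of diameter $O(R^{-29})$ is $O(R^{-9m})$. This remains true conditionally on the state glued to any one state $s'\ne s$ on the same side.
\end{lemma}

\begin{proof}
By (\ref{eq-jump}), $b$ determines the direction of the foot of the opposite state up to $O(R^{-39})$. From either side of the cuff, this direction is, up to sign and an error $O(R^{-39})$, that of a uniformly chosen foot in a given cell. By Lemma \ref{lem-count}, the cell contains $\asymp\mathcal NR^{-20(m+1)}$ feet. Only $O(\mathcal NR^{-20-29m})$ of them have their direction in a given set of diameter $O(R^{-29})$. The conditioning removes at most one foot from the cell.
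\end{proof}

\section{A cover of small degree}

Throughout this section $\lambda=1/2000$.

\subsection{The height function}

\begin{lemma}\label{lem-height}
If $\tau$ is small enough, there is a $1$-Lipschitz function $h:\Ha^2\to\R$ with the following properties.
\begin{enumerate}
\item $h(Ux)=h(x)+\chi(U)$ for a homomorphism $\chi:\pi_1(\Sigma_0)\to\frac{|\alpha|}2\Z$.
\item Along each lift of $\alpha$, the function $h$ is an arclength parameter.
\item Along each lift of the third cuff, $h$ varies by at most $\lambda R/10$.
\item We have $\int_{\Ha^2}\Theta(x,y)\,dy\le C$ for every $x$, where
$$
\Theta(x,y)=\exp\Big(-\tfrac32\dis(x,y)+\big(\tfrac32-\lambda\big)|h(y)-h(x)|\Big).
$$
\end{enumerate}
\end{lemma}

\begin{proof}
In this proof the implicit constants in $O(\tau)$ are absolute. The standard collar of $\alpha$ has metric $dr^2+\cosh^2r\,dt^2$, with $\cosh r\asymp1/\tau$ at its boundary. The complement of the collar is connected, and ranges over a precompact family of surfaces as $\tau\to0$. Since $\alpha$ is nonseparating, $dt$ extends to a closed form with periods in $|\alpha|\Z$ and $C^1$ norm $O(\tau)$ outside the collar.

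The first two twists are equal, so the rotation of $P$ which exchanges the first two cuffs extends to an involution of $\Sigma_0$. It reverses $\alpha$ and preserves the oriented third cuff. Replace the form by its anti-invariant part, and let $h$ be a primitive. The third cuff now has period zero and avoids the collar. This proves (1)--(3).

Let $a=\frac32-\lambda$, and choose $\eta>0$ so that $a_0=a(a-1)+\eta a^2<\frac34$. Let $\zeta$ be a cutoff function supported in the collar, equal to one at distance at least one from its boundary. For either sign put
$$
\phi=e^{\pm ah}(\eta+\zeta\cosh^{-a}r).
$$
On the collar, $e^{\pm at}\cosh^{-a}r$ is an eigenfunction of $\Delta$ with eigenvalue $a(a-1)$, and $\Delta e^{\pm at}=a^2e^{\pm at}\cosh^{-2}r$. So $\Delta\phi\le a_0\phi$ where $\zeta=1$. Elsewhere $\Delta\phi=O(\tau)e^{\pm ah}$, and the same inequality holds for small $\tau$. We now fix $\tau$.

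The positive function $\phi$ dominates the Green potential of $(\frac34-\Delta)\phi\ge(\frac34-a_0)\phi$ for the operator $\frac34-\Delta$. The Green function of this operator is at least $ce^{-3\dis/2}$. Hence $\int e^{-3\dis(x,y)/2}\phi(y)\,dy\le C\phi(x)$. Since $\phi\asymp e^{\pm ah}$, adding the estimates for the two signs proves (4).
\end{proof}

Let
$$
W(x)=\big\{y:\ \dis(x,y)\le4H,\ \ \dis(x,y)\le|h(y)-h(x)|+10\lambda H\big\}.
$$
Let $\Cu(x)$ be the set of lifts of the third cuff which meet $W(x)$. On $W(x)$ we have $\Theta\ge e^{-19\lambda H}$, and $\log\Theta$ is Lipschitz. So the union of the sets $W(x')$, for $x'$ in a unit ball, is covered by $O(e^{19\lambda H})$ unit balls.

\subsection{Separating cuff lines}

\begin{lemma}\label{lem-cover}
There is a cover $\Sigma=\Ha^2/\Lambda$ of $\Sigma_0$, of degree at most $e^{C_0R}$, with the following properties.
\begin{enumerate}
\item $\chi(\Lambda)\subset L\Z$ for some $L\ge4H$.
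\item If $\dis(x,y)\le20H$ and $\Cu(x)\cap\Cu(y)\ne\emptyset$, then the lines in $\Cu(x)\cup\Cu(y)$ have distinct images in $\Sigma$.
\item If the images of $\Cu(x)$ and $\Cu(y)$ share at least two cuffs, then the hypothesis of (2) holds after moving $y$ by an element of $\Lambda$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Step 1.} We first find a cover $P_1\to P$, whose topological type is independent of $R$, with two properties. Every essential geodesic arc of length at most $50H$ joins distinct boundary components. Any two such arcs which join the same components are properly homotopic.

Lifts of seams are at least $R/2$ apart, so such an arc passes through at most $J=600C_0+2$ hexagons. Collapse the cuffs of $P$ to points, and regard the hexagons as equilateral triangles with angles $\pi/(J+1)$. The triangles crossed by the arc develop onto a strictly convex polygon. So the arc is homotopic to a geodesic segment of bounded length between cone points. By residual finiteness, this triangle orbifold has a finite surface cover whose injectivity radius exceeds that bound. The corresponding cover of $P$ is $P_1$.

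\emph{Step 2.} The twisted double $\Sigma_1$ of $P_1$ covers $\Sigma_0$. Let $\mathbb F$ be the fundamental group of the graph dual to its cuffs. Let $\wh\Sigma\to\Sigma_1$ be the associated $\mathbb F$-cover, whose dual graph is a tree. By Step 1, a common perpendicular of length at most $50H$ between two cuff lines follows a reduced path in this tree. So distinct cuff lines within $50H$ of each other have distinct images in $\wh\Sigma$. In particular, (2) holds for $\wh\Sigma$.

Now let $\ell\in\Cu(x)\cap\Cu(y)$. Suppose that $\ell'\in\Cu(x)$ and $\ell''\in\Cu(y)$ have the same image in $\wh\Sigma$, different from that of $\ell$. The perpendiculars from $\ell$ to $\ell'$ and $\ell''$ follow the same path in the tree, so their first subarcs are homotopic. Move $y$ and $\ell''$ by an element of $\pi_1(\wh\Sigma)$ which stabilizes $\ell$, so that both perpendiculars first meet the same line $\ell_1$. This element lies in $\ker\chi$.

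Both $\ell'$ and $\ell''$ now project to $\ell$ inside the projection of $\ell_1$. That projection has length at most $R$, because $\ell_1$ is disjoint from its translate by $R$ along $\ell$. Each of $x,y$ lies within $8H$ of it. Hence
\begin{equation}\label{eq-close}
\dis(x,y)\le16H+R\le20H.
\end{equation}

\emph{Step 3.} Call two cuffs of $\wh\Sigma$ \emph{linked} if they have lifts in sets $\Cu(x)$ and $\Cu(y)$ with $\Cu(x)\cap\Cu(y)\ne\emptyset$. The cuffs have length $O(R)$, and the relation $y\in W(x)$ is symmetric. Applying the covering bound for $W$ four times, we see that a cuff is linked to at most $R^{O(1)}e^{76\lambda H}$ others. They lie within distance $O(R^2)$ of it in the tree. So, up to conjugacy, at most $R^{O(1)}e^{76\lambda H}$ nontrivial elements of $\mathbb F$ move some cuff to a linked one, and they have word length $O(R^2)$.

We separate these elements by reduction modulo a prime, as in \cite{bou}. Embed $\mathbb F$ in $\mathrm{SL}_2(\Z)$. For each such element $f$ choose a nonzero entry of $f-1$; its size is at most $e^{O(R^2)}$. By Chebyshev's estimate, some prime at most $R^{O(1)}e^{76\lambda H}$ divides none of these entries. This gives a quotient $\Sigma_2$ of $\wh\Sigma$, of degree at most $R^{O(1)}e^{228\lambda H}$ over $\Sigma_0$, in which distinct linked cuffs remain distinct.

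Choose $L\in|\alpha|\Z$ with $4H\le L\le5H$, and put $\Lambda=\pi_1(\Sigma_2)\cap\chi^{-1}(L\Z)$. The degree bound holds because $228\lambda H<0.7\,C_0R$. Properties (1) and (2) are clear. For (3), move $y$ so that $\Cu(x)$ and $\Cu(y)$ share a line $\ell$. Their lines over a second common cuff are linked, so they have the same image in $\wh\Sigma$. The element used in Step 2 belongs to $\Lambda$, and (\ref{eq-close}) applies.
\end{proof}

\subsection{The active cuffs}
From now on $\Sigma$ is the cover from Lemma \ref{lem-cover}. Lines over active cuffs are called active.

\begin{lemma}\label{lem-active}
The active cuffs can be chosen so that the following holds. If $d_0\le\dis(x,z)\le H$, there is an active line $\ell$ with $\dis(x,\ell)=\dis(x,z)+O(1)$. The projection $z'$ of $x$ to $\ell$ is within $200\log R$ of $z$, and no other active line comes within $10\log R+5$ of $z'$.
\end{lemma}

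\begin{proof}
Declare each cuff over the third cuff active with probability $R^{-12}$, independently. It suffices to treat $x,z$ in the lift of a $1$-net of $\Sigma$, with the radii $160\log R$ and $10\log R+6$. Modulo $\Lambda$ there are $e^{O(R)}$ such pairs.

On the circle about $x$ through $z$ there are $R^{50}$ points within $150\log R$ of $z$ which are pairwise at least $30\log R$ apart. Near each of them choose a lift of the third cuff whose two ends make a definite angle with the direction towards $x$. Such a lift exists within bounded distance, because $\Sigma_0$ ranges over a compact family and no orbit of $\pi_1(\Sigma_0)$ on the circle at infinity is finite. The projection of $x$ to this lift is within bounded distance of the chosen point.

Consider the balls of radius $10\log R+6$ about these projections. Each ball meets $O(R^{11})$ lifts of the third cuff, and each lift meets $O(1)$ balls. So we can keep $R^{30}$ balls, no two of which meet the same lift. All these lifts belong to $\Cu(z)$, so by Lemma \ref{lem-cover}(2) they are activated independently. With probability at least $R^{-12}/2$, the chosen line is the only active line meeting its ball. The probability that this fails for all the balls is at most $\exp(-R^{17})$. A union bound completes the proof.
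\end{proof}

\subsection{Lines which distinguish two points}

\begin{lemma}\label{lem-lines}
For any $x,y\in\Sigma$ there are lifts $\wt x,\wt y$, and lines $\ell_1,\dots,\ell_K$ over distinct active cuffs $\gamma_1,\dots,\gamma_K$, with the following properties.
\begin{enumerate}
\item We have $\dis(\wt x,\ell_k)=d_k+O(1)$. No other active line comes within $10\log R+5$ of the projection of $\wt x$ to $\ell_k$.
\item For $w\in\{\wt x,\wt y\}$, the sum of $E(w,\ell)$ over all lifts $\ell\ne\ell_k$ of $\gamma_k$ is at most $R^{-10}e^{-2d_k}$.
\item One of the following holds for all $k$:
\begin{enumerate}
\item $E(\wt y,\ell_k)=O(R^{-10}e^{-2d_k})$;
\item $\dis(\wt x,\wt y)\le10\log R$ and $\dis(\wt y,\ell_k)\ge\dis(\wt x,\ell_k)+\frac12\dis(\wt x,\wt y)$.
\end{enumerate}
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Sigma$ the function $h$ is defined modulo $L$. Replacing $h$ by $-h$ if necessary, we assume that $h(x)-h(y)\in[0,L/2]$ modulo $L$.

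Fix $\wt x$ and a direction at $\wt x$. By compactness, some lift of $\alpha$ at bounded distance from $\wt x$ is seen entirely within angle $1/10$ of that direction. Take the ray from $\wt x$ to the end of this lift where $h\to+\infty$. Along the ray, $h-h(\wt x)$ is arclength up to $O(1)$. Apply Lemma \ref{lem-active} to its point at distance $d_k$ to obtain $\ell_k$. Then (1) holds, and $\ell_k$ is seen within angle $1/5$ of the chosen direction. Also $\ell_k\in\Cu(\wt x)$, so the cuffs $\gamma_k$ are distinct.

Let $w$ be any lift of $x$ or $y$. By Lemma \ref{lem-height}(3), and since $d_k\le L/4$, every point $z$ within distance one of any lift of $\gamma_k$ satisfies
$$
|h(z)-h(w)|\ge d_k-\lambda H/5.
$$
If moreover $\dis(w,z)\ge|h(z)-h(w)|+10\lambda H-2$, it follows that
$$
e^{-2\dis(w,z)}\le C\,\Theta(w,z)\,e^{-5\lambda H-(2-\lambda)|h(z)-h(w)|}\le C\,\Theta(w,z)\,e^{-2d_k-3\lambda H}.
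$$
The integral of $e^{-(2-1/R)\dis(w,z)}$ over the region $\dis(w,z)\ge4H-1$ is $O(e^{-4H})$. Compare each $E(w,\ell)$ with an integral over the unit ball about the projection of $w$ to $\ell$. These balls have multiplicity $O(R)$, so Lemma \ref{lem-height}(4) gives
\begin{equation}\label{eq-tail}
\sum_{\substack{\ell\text{ over }\gamma_k\\ \ell\notin\Cu(w)}}E(w,\ell)\le CRe^{-2d_k-3\lambda H}\le R^{-10}e^{-2d_k}.
\end{equation}
By Lemma \ref{lem-cover}(2), this proves (2) for $\wt x$. It remains to choose $\wt y$ and the direction.

Suppose the images of $\Cu(\wt x)$ and $\Cu(\wt y)$ share at most one cuff. Two opposite directions produce disjoint sets of cuffs $\gamma_k$, so one of them avoids the shared cuff. For that direction, (\ref{eq-tail}) gives (2) and (3a).

Otherwise choose $\wt y$ by Lemma \ref{lem-cover}(3). Then no lift of $\gamma_k$ other than $\ell_k$ belongs to $\Cu(\wt y)$, and (2) holds. Choose the direction which points directly away from $\wt y$, or any direction if $\wt y=\wt x$. Convexity of the distance to $\ell_k$ gives
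$$
\dis(\wt y,\ell_k)\ge\dis(\wt x,\ell_k)+\tfrac12\dis(\wt x,\wt y).
$$
This is (3b) if $\dis(\wt x,\wt y)\le10\log R$, and it implies (3a) otherwise.
\end{proof}

\section{Proof of Theorem \ref{thm-measure}}

Let $\bx=(x,s)$ and $\by=(y,s')$ be marked points, and write $\K=\K(\bx,\by)$. Apply Lemma \ref{lem-lines} to $x$ and $y$. Each outcome $\sigma$ gives two coverings $\Ha^2\to S_\sigma$. The first sends $\wt x$ to $\bx$, and the second sends $\wt y$ to $\by$. We normalize the corresponding bent planes on the tiles of $\wt x$ and $\wt y$, independently of $\sigma$.

\begin{lemma}\label{lem-step}
Fix $k$, and fix $\sigma_\gamma$ for every cuff other than $\gamma_k,\dots,\gamma_K$. Call a value of $\sigma_{\gamma_k}$ dangerous if some values of $\sigma_{\gamma_{k+1}},\dots,\sigma_{\gamma_K}$ complete it to an outcome in $\K$. The probability of a dangerous value is $O(R^{-9m})$.
\end{lemma}

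\begin{proof}
Let $\mathcal F$ consist of all lifts of $\gamma_k,\dots,\gamma_K$. Each bent plane is already determined outside the half-planes which $\mathcal F$ cuts off from its base point. Since $e^{-2d_{j+1}}=R^{-10}e^{-2d_j}$, Lemma \ref{lem-lines} gives
\begin{equation}\label{eq-others}
\sum_{\ell\in\mathcal F\setminus\{\ell_k\}}E(w,\ell)=O(R^{-10}e^{-2d_k})
\end{equation}
for every $w$ within distance one of $\wt x$ or $\wt y$. In particular, no line of $\mathcal F$ separates $\wt x$ from $\ell_k$. So in the first covering, the state $s_k$ of the tile in front of $\ell_k$ is already determined.

In case (3b), the state $s_k'$ of this tile in the second covering is determined as well. If $s_k'\ne s_k$, we condition also on the state to which $s_k'$ is glued across $\ell_k$.

Let $\sigma,\sigma'\in\K$ be two outcomes consistent with all these data. Let $b,b'$ be the bends of their first bent planes along $\ell_k$. By Lemma \ref{lem-spread}, it suffices to prove that
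\begin{equation}\label{eq-goal}
|b-b'|=O(R^{-29}).
\end{equation}
Put $\Psi=\psi(-\dis(\wt x,\ell_k))\asymp e^{-2d_k}$. We compare the displacements of the two sheets.

\emph{The sheet through $\bx$.} Let $F,F'$ be the two minimal planes, given by functions $u,u'$. Let $w,w'$ lie within $1/R$ of $\wt x$. Near $\wt x$ both planes are graphs in the same chart (\ref{eq-graph}). This chart is $(1+o(1))$-bilipschitz there, and $u$ is $O(R^{-19})$-Lipschitz. Hence
$$
\dis(F(w),F'(w'))\ge(1-o(1))\,|u'(w')-u(w')|.
$$
The left side is $O(1/R)$, so it is also the distance in $M$. By (\ref{eq-effect}) and (\ref{eq-others}),
\begin{equation}\label{eq-x}
\dis_M(F_\sigma(w),F_{\sigma'}(w'))\ge(1-o(1))\,\Psi\,|b-b'|-CR^{-29}\Psi.
\end{equation}

\emph{The point $\by$.} We claim that
\begin{equation}\label{eq-y}
\dis_M(F_\sigma(\by),F_{\sigma'}(\by))\le(e^{-\iota}+o(1))\,\Psi\,|b-b'|+CR^{-29}\Psi.
\end{equation}
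In case (3a), this follows from (\ref{eq-upper}) and (\ref{eq-others}). In case (3b), the projections of $\wt x$ and $\wt y$ to $\ell_k$ are $o(1)$ apart, so (\ref{eq-effect}) applies at $\wt y$. There are then two possibilities.
\begin{itemize}
\item If $s_k'\ne s_k$, the second bent plane has the same bend along $\ell_k$ in both outcomes. Only the error term remains.
\item If $s_k'=s_k$, the two coverings coincide, so the bend changes by a vector of length $|b-b'|$. By the definition of $\K$ we then have $\dis(\wt x,\wt y)\ge\iota$. So (3b) gives $\psi(-\dis(\wt y,\ell_k))\le(e^{-\iota}+o(1))\Psi$.
\end{itemize}
This proves (\ref{eq-y}).

Both outcomes lie in $\K$, so we can choose $w,w'$ such that the left side of (\ref{eq-x}) exceeds that of (\ref{eq-y}) by at most $6\delta$. Since $\delta=O(R^{-29}\Psi)$, we obtain
$$
(1-e^{-\iota}-o(1))\,|b-b'|\le CR^{-29},
$$
which is (\ref{eq-goal}).
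\end{proof}

Condition on the permutations at all cuffs other than $\gamma_1,\dots,\gamma_K$, and reveal $\sigma_{\gamma_1},\dots,\sigma_{\gamma_K}$ in order. The event $\K$ requires a dangerous value at every step. Since $m=n-2\ge3$, Lemma \ref{lem-step} gives
$$
\mathbb P(\K)\le(CR^{-9m})^K\le R^{-26K}.
$$
Together with the degree bound in Lemma \ref{lem-cover}, this proves Theorem \ref{thm-measure}. \qed

\end{document}
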